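\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\bs}{\backslash}
\newcommand{\hf}{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Low-lying zeros for $\SO_{2n+1}$]
{Low-lying zeros for generic cusp forms on odd orthogonal groups:\\ Prime conductor case}
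\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the generalized Riemann hypothesis, we determine the one-level density of low-lying zeros
for generic cusp forms on $\SO_{2n+1}$ of large prime conductor and of either root number.
The Fourier transform of the test function may be supported anywhere in $(-n-1,n+1)$,
and the lower order terms are obtained with a power saving.
The proof rewrites the Kloosterman terms of the Petersson formula
as averages over automorphic representations of $\GL_1,\dots,\GL_n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Katz and Sarnak \cite{KS} conjectured that the zeros near the central point in a family of $L$-functions
behave like the eigenvalues near $1$ of a large random matrix in a compact classical group.
The basic statistic is the one-level density,
and progress is measured by the support allowed for the Fourier transform of the test function.
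For orthogonal families the interval $(-1,1)$ is a threshold, since inside it the two root numbers give the same density.
Iwaniec--Luo--Sarnak \cite{ILS} crossed this threshold.
Under the generalized Riemann hypothesis (GRH), they reached $(-2,2)$ for elliptic newforms of large level and of either sign.
With an additional average over the level, and again under GRH,
\begin{itemize}
\item Baluyot--Chandee--Li \cite{BCL} reached $(-4,4)$ without separating the signs; and
\item Chandee--Li--Milinovich \cite{CLM} reached $(-3,3)$ for each sign.
\end{itemize}
These are the largest ranges that we know of for orthogonal families.
For groups of higher rank, the results of Kowalski--Saha--Tsimerman \cite{KST} and Shin--Templier \cite{ST} concern small supports.
In this paper we show that the admissible support can be made to grow with the rank.
\vskip 10pt

Here is the setting.
Let $G$ be the split group $\SO_{2n+1}$ over $\Q$.
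Fix a generic discrete series representation $\pi_\infty$ of $G(\R)$ whose parameter is sufficiently far from the walls.
For an odd prime $N$ and a sign $\epsilon$, let $\FF^\epsilon(N)$ be the set of cuspidal representations $\pi$
with real component $\pi_\infty$ that contain a paramodular form of level $N$,
with the appropriate Atkin--Lehner sign and with nonzero first Whittaker coefficient.
The square of that coefficient defines a weight $\bw(\pi)>0$, which is the Petersson weight when $n=1$.
The precise definitions are in Section \ref{sec.statement}.
The weights add up to $1+o(1)$.
Apart from boundedly many members of conductor $1$, whose weights tend to $0$,
the standard $L$-functions $L(s,\pi)$ have degree $2n$, conductor $N$ and root number $\epsilon$.

Let $\phi$ be an even function with $\widehat\phi\in C_c^\infty(\R)$, and put
\[
D(\pi,\phi)=\sum_{\gamma}\phi\Big(\frac{\gamma\log N}{2\pi}\Big),
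\]
where $\frac12+i\gamma$ runs over the zeros of the completed $L$-function.
By $\mathrm{GRH}_n$ we mean the Riemann hypothesis for the standard and the exterior square $L$-functions
of all unitary cuspidal representations of $\GL_r(\A)$ with $r\le n$.

\begin{thm}[see Theorem \ref{precise}]\label{main}
Assume $\mathrm{GRH}_n$. If $\widehat\phi$ is supported in $(-n-1,n+1)$, then
\[
\lim_{N\to\infty}\sum_{\pi\in\FF^\epsilon(N)}\bw(\pi)D(\pi,\phi)
=\int_\R\phi(x)\Big(1+\epsilon\,\frac{\sin 2\pi x}{2\pi x}\Big)dx+\frac{1-\epsilon}{2}\,\phi(0).
\]
This is the density of $\SO(\mathrm{even})$ for $\epsilon=1$, and that of $\SO(\mathrm{odd})$ for $\epsilon=-1$.
\end{thm}

\begin{cor}\label{nonvan}
Assume in addition the Riemann hypothesis for the members of the family.
As $N\to\infty$, the weighted proportion of $\pi\in\FF^+(N)$ with $L(\frac12,\pi)\neq0$ is at least
$(1-\frac1{2n+2})^2-o(1)$,
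and that of $\pi\in\FF^-(N)$ with $L'(\frac12,\pi)\ne0$ is at least $1-\frac1{(2n+2)^2}-o(1)$.
\end{cor}

\begin{rem}
\begin{enumerate}
\item
For $n=1$ we recover the support $(-2,2)$ and the proportions $9/16$ and $15/16$ of \cite{ILS},
for large fixed weight and with Petersson weights.
The support exceeds that of \cite{CLM} for $n\ge3$, and that of \cite{BCL} for $n\ge4$.
No average over the level is taken.
\item
We do not assume the Ramanujan conjecture for $\GL_r$.
\item
We do not remove the weights $\bw(\pi)$, and we do not treat small $\pi_\infty$.
\end{enumerate}
\end{rem}

The starting point is the Petersson formula for $G$.
Its geometric side consists of Kloosterman sums for $2^n$ Weyl elements, and we do not estimate any of them.
We sort the Weyl elements by an integer $0\le r\le n$,
and observe that those with a given $r$ add up to a Whittaker coefficient of a Poincar\'e series on $\GL_r$.
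The spectral expansion of this series is computed by the local functional equation for $\SO_{2n+1}\times\GL_r$.
The result is an exact and unconditional identity (Theorem \ref{recip}),
in which a representation $\tau$ of $\GL_r(\A)$ occurs with the local weights
\[
\int\frac{\gamma(\frac12+s,\pi_v\times\tau_v)}{\gamma(2s,\tau_v,\wedge^2)}\,d\mu_v(\pi_v).
\]
The numerator has large degree, so only those $\tau$ of small conductor matter.
The Riemann hypothesis for $L(s,\tau)$ then gives cancellation in the sum over primes,
except when $L(s,\tau)$ has a pole.
For $r=1$ the pole produces the dependence on $\epsilon$.
For $r\ge2$ we show that the poles contribute only to the error term.
\vskip 10pt

Several ingredients have earlier sources.
For $r=1$ our identity is the expansion of Kloosterman sums in Dirichlet characters used in \cite{ILS}.
Passing from one automorphic family to another is the principle of spectral reciprocity \cite{BLM,JNu},
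and it is also central in \cite{BCL}.
The expression of gamma factors as Mellin transforms of Bessel functions goes back, for $\SO_{2n+1}$, to \cite{CPS}.
At the prime $N$ we compare degrees in a functional equation with variable Satake parameters.
This is the method of local newform theory; see \cite{JPSS}, \cite{Ts}, \cite{Ch} and \cite[Section 4]{At}.
\vskip 10pt

Section \ref{sec.statement} defines the family and gives the precise form of Theorem \ref{main}.
Section \ref{sec.RS} treats the local Rankin--Selberg integrals and the paramodular vectors.
The local transforms are computed in Section \ref{sec.transform}, and the global identity is proven in Section \ref{sec.recip}.
The zeros are studied in Section \ref{sec.zeros}.

\subsection*{Notation}
The letters $\ell$ and $p$ denote primes, and $\psi$ is the standard character of $\A/\Q$.
Additive measures are self-dual.
Global $L$-functions do not include the archimedean factor.
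Local factors are those of the Langlands parameters; they agree with those of Shahidi by \cite{JS,CST}.
We write $\eta$ for an arbitrarily small positive number.
Implied constants may depend on $n$, $\pi_\infty$, $\phi$, $\eta$ and, locally uniformly, on the real parts of complex variables.

Let $dg$ be the Haar probability measure on the compact form of $\Sp_{2n}(\C)$.
For a partition $\lambda$ with at most $n$ parts, $\spc_\lambda$ is the irreducible character of $\Sp_{2n}(\C)$
and $s_\lambda$ is the Schur polynomial.
For at most $n+1$ small variables $x_i$ we have Littlewood's identity (see \cite{KT})
\begin{equation}\label{cauchy}
\prod_i\det(1-x_ig)^{-1}=\prod_{i<j}(1-x_ix_j)^{-1}\sum_\lambda s_\lambda(x)\,\spc_\lambda(g).
\end{equation}

\section{Statement of the main theorem}\label{sec.statement}
This section fixes the local data, defines the weights, and states the result with its lower order terms.

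\subsection{Groups}
Let $G$ be the special orthogonal group of the form $x_0^2+\sum_{i=1}^nx_ix_{-i}$
in the basis $e_1,\dots,e_n,e_0,e_{-n},\dots,e_{-1}$.
Let $U$ be its upper triangular unipotent subgroup.
We regard $\psi$ as a character of $U$ through the sum of the simple root coordinates.
If $g$ has Iwasawa torus component $(t_1,\dots,t_n)$, we put $\|g\|=\max_i|t_i|^{\pm1}$.
We use the same conventions for $\GL_r$ and its subgroup $U_r$.

The parameter of $\pi_\infty$ is the sum of the representations induced from $(z/\bar z)^{k_i}$,
where $k_1>\dots>k_n>0$ lie in $\frac12+\Z$.
We assume that $k_n\ge A$ and $k_i-k_{i+1}\ge A$, where $A$ is large in terms of $n$.
By the bounds for the exponents of discrete series \cite{TV} and the asymptotics of Whittaker functions \cite[Chapter 15]{W2},
\begin{equation}\label{decay}
|W(g)|\le \nu(W)\|g\|^{-B}\qquad (W\in\WW(\pi_\infty,\psi))
\end{equation}
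for a continuous seminorm $\nu$, where $B\to\infty$ as $A\to\infty$.
Fix a $K$-finite $W_\infty\in\WW(\pi_\infty,\psi)$ with $W_\infty(1)=1$.
Put $\epsilon_N=\epsilon\cdot\varepsilon(\frac12,\pi_\infty)$.

Let $J\subset G(\Q_N)$ be the stabilizer of the lattice spanned by $Ne_0$ and by $e_i$, $Ne_{-i}$ for $1\le i\le n$.
For the form divided by $N$, this lattice has discriminant group $\Z/N\Z$, on which $J$ acts by $\pm1$.
The kernel is the paramodular group of level $N$ \cite{G}, which is a parahoric subgroup.
Let $\chi$ be the character of $J$ that is $1$ on this kernel and $\epsilon_N$ on the other coset.

Let $W_N$ be the function supported on $UJ$ with $W_N(uk)=\psi(u)\chi(k)$.
For $\ell\ne N$, let $W_\ell^\circ$ be the function supported on $UG(\Z_\ell)$ with $W_\ell^\circ(uk)=\psi(u)$.

\subsection{The family}
Consider the cusp forms $\xi$ on $G(\A)$ that are images of $W_\infty$ under embeddings of $\pi_\infty$,
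are fixed by $G(\Z_\ell)$ for $\ell\neq N$, and transform under $J$ by $\chi$.
They form a finite dimensional space. Let $W_\xi$ be the Whittaker function of $\xi$, and set
\[
\bw(\pi)=c_N\sum_\xi|W_\xi(1)|^2,\qquad
c_N=\int_{U(\A)\bs G(\A)}\Big|W_\infty W_N\prod_{\ell\ne N}W^\circ_\ell\Big|^2,
\]
where $\xi$ runs over an orthonormal basis of the $\pi$-isotypic part.
Let $\FF^\epsilon(N)$ be the set of $\pi$ with $\bw(\pi)>0$.

Such a $\pi$ is globally generic.
It therefore has a strong lift to $\GL_{2n}$, which is a sum of cuspidal representations of symplectic type \cite{CKPS,GRS,JS}.
These are regular algebraic and self-dual, so every $\pi_\ell$ is tempered \cite{Ca}.
We write $g_\ell(\pi)\in\Sp_{2n}(\C)$ for the Satake parameter at $\ell\neq N$.
The next lemma is proven in Section \ref{sec.para}.

\begin{lem}\label{cond}
Each $\pi\in\FF^\epsilon(N)$ has either conductor $1$, or conductor $N$ and root number $\epsilon$.
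\end{lem}

\subsection{Lower order terms}
Put $X(s)=L(\frac12-s,\pi_\infty)/L(\frac12+s,\pi_\infty)$ and, for $\re(s)>0$,
\[
Z(s)=\prod_\ell\Big(\sum_{j=0}^{n-1}\ell^{-j(1+2s)}+\frac{\ell^{-n(1+2s)}}{1-\ell^{-1}}\Big).
\]
The quotient $Z(s)/\zeta(1+2s)$ is holomorphic and bounded for $\re(s)\ge-\frac18$, and it equals $1$ at $s=0$.

\begin{thm}\label{precise}
Assume $\mathrm{GRH}_n$, and let $\widehat\phi$ be supported in $[-\sigma,\sigma]$ with $\sigma<n+1$.
There is $\delta=\delta(n,\sigma)>0$ such that, for any $0<b<1$,
\begin{align*}
\sum_{\pi\in\FF^\epsilon(N)}\bw(\pi)D(\pi,\phi)
&=\widehat\phi(0)+\frac2{\log N}\int_\R\re\frac{L'}{L}\Big(\frac12+\frac{2\pi ix}{\log N},\pi_\infty\Big)\phi(x)\,dx\\
&\quad+\frac2{\log N}\sum_p\sum_{j=1}^n\frac{\log p}{p^j}\,\widehat\phi\Big(\frac{2j\log p}{\log N}\Big)\\
&\quad-\frac{\epsilon}{\pi i}\int_{(b)}N^{-s}X(s)Z(s)\,\phi\Big(\frac{s\log N}{2\pi i}\Big)ds+O(N^{-\delta}).
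\end{align*}
\end{thm}

The main terms have the shape predicted by the ratios conjecture \cite{CFZ,CS}.

\section{Rankin--Selberg integrals}\label{sec.RS}
In this section we work over $\Q_v$ and fix $1\le r\le n$. Put $\rho=n-\frac{r+1}2$.

\subsection{The functional equation}
Let $\bm\colon\GL_r\to G$ be the embedding given by the action on $e_1,\dots,e_r$.
Let $Y$ be the unipotent radical of the stabilizer of their span.
Let $H$ be the special orthogonal group of the span of $e_{\pm1},\dots,e_{\pm r}$, and $V'$ the orthogonal complement of this span.
Put $Z_H=H\cap Y$ and $U_H=H\cap U$.
Define $w=w_r\in G(\Z)$ by
\[
we_{\pm i}=(-1)^ie_{\mp(r+1-i)}\quad(1\le i\le r),\qquad w|_{V'}=(-1)^r.
\]
Conjugation by $w$ preserves $H$, $\bm(U_r)$ and $\psi|_{\bm(U_r)}$.
For $0\le j\le n-r$, let $X_j$ be generated by the root groups of $t_{r+k}/t_i$ with $i\le r$ and $k\le j$.
We view its elements as $j\times r$ matrices.

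Let $\pi$ and $\tau$ be irreducible generic representations of $G$ and $\GL_r$.
Let $f$ lie in the representation of $H$ unitarily induced from $\WW(\tau,\psi^{-1})|\det|^s$, regarded as a scalar function.
For $W\in\WW(\pi,\psi)$ put
\begin{align*}
\Psi(W,f)&=\int_{U_H\bs H}\int_{X_{n-r}}W(\bar xh)f(h)\,d\bar x\,dh,\\
\Psi^*(W,f)&=\int_{U_H\bs H}\int_{X_{n-r}}W(\bar xhw)f^*(h)\,d\bar x\,dh,
\qquad f^*(h)=\int_{Z_H}f(w^{-1}zhw)\,dz.
\end{align*}
The intertwining integral $f^*$ is understood by meromorphic continuation.

\begin{thm}[Soudry \cite{So1,So2,So3}; see also \cite{Ka}]\label{FE}
The integrals $\Psi$ and $\Psi^*$ converge in a right and a left half-plane respectively, and continue meromorphically.
They satisfy
\[
\Psi^*(W,f)=\Gamma(s,\pi,\tau)\Psi(W,f),\qquad
\Gamma(s,\pi,\tau)=\frac{\gamma(\frac12+s,\pi\times\tau,\psi)}{\gamma(2s,\tau,\wedge^2,\psi)}.
\]
\end{thm}

Here we suppress a factor $\omega_\tau(c)|c|^{rs}|c'|^{1/2}$,
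where $c,c'\in\pm2^\Z$ depend only on $n$, $r$ and the choice of coordinates.
It is trivial for unramified $\tau$ at odd primes, and its product over all places is $1$ for automorphic $\tau$.
It therefore has no effect on what follows.

\subsection{Exchange of roots}
Let $P_r$ be the mirabolic subgroup of $\GL_r$.
We give $\GL_r(\Z_\ell)$ volume $1$, and use $|\det h|^{-r}\prod dh_{ij}$ on $\GL_r(\R)$.
The right Haar measure $dp$ on $P_r$ is normalized so that, at the identity, $dh$ is the product of $dp$ and the measure on the last row.
For $W'\in\WW(\tau,\psi^{-1})$ and $0\le j\le n-r$ put
\begin{align*}
I_j(W)&=\int_{U_r\bs\GL_r}\int_{X_j}W(\bm(h)\bar x)W'(h)|\det h|^{s-\rho}\,d\bar x\,dh,\\
I_{-1}(W)&=\int_{U_r\bs P_r}W(\bm(p))W'(p)|\det p|^{s-\rho-1}\,dp,\\
I^*(W)&=\int_{U_r\bs\GL_r}\int_{Y'}W(w\bm(h)u)W'(h)|\det h|^{s+\rho}\,du\,dh.
\end{align*}
Here $Y'\subset Y$ is generated by the root groups of $t_it_j$ with $i\le r$ and $i<j\le n$,
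so that $Y'=Z_H\cdot w^{-1}X_{n-r}w$.

Let $\varphi$ be a test function on the group $\bar Z_H$ opposite to $Z_H$.
Let $f$ be supported on the open cell, with
$f(z\bm(h)\bar z)=|\det h|^{s+(r-1)/2}W'(h)\varphi(\bar z)$.
Integrating over the open cell, after collapsing the integrals over $U_H\bs H$ and $Z_H$ in $\Psi^*$, we get
\begin{equation}\label{cell}
\Psi(W,f)=I_{n-r}(W_\varphi),\qquad \Psi^*(W,f)=I^*(W_\varphi)
\end{equation}
whenever the right hand sides converge absolutely. Here $W_\varphi=\int\varphi(\bar z)W(\cdot\,\bar z)\,d\bar z$.

For $y\in\Q_v^r$ let $u_j(y)\in Y$ be the product of the root elements with coordinates $y_1,\dots,y_r$
for the roots $t_i/t_{r+j+1}$ if $j<n-r$, and for the roots $t_i$ if $j=n-r$.
Then $Y=Y'\,u_{n-r}(*)\cdots u_0(*)$.
For a Schwartz function $\varphi$ on $\Q_v^r$ put
\[
T_j(\varphi)W=\int\varphi(y)\psi^{-1}(u_j(y))W(\cdot\,u_j(y))\,dy.
\]

\begin{lem}\label{exchange}
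In the range of absolute convergence, $I_j(T_j(\varphi)W)$ tends to $I_{j-1}(W)$ as $\widehat\varphi$ tends to the delta measure at $0$.
At a finite place, equality holds if $\varphi$ is the characteristic function of a lattice
that is large in terms of open subgroups fixing $W$ and $W'$.
If $W$ is fixed by $\GL_n(\Z_\ell)$ and $U(\Z_\ell)$, then $I_{n-r}(W)=I_0(W)$.
\end{lem}
\begin{proof}
Moving $u_j(y)$ to the left of $\bm(h)\bar x$, for $\bar x\in X_j$, multiplies $W$ by $\psi(\xi\cdot y)$.
Here $\xi$ is the last row of $\bar x$ if $j\ge1$, and the last row of $h$ if $j=0$.
Moreover $\psi(u_j(y))$ is $1$ for $j\geq1$ and $\psi(y_r)$ for $j=0$.
So $T_j(\varphi)$ inserts in $I_j$ the factor $\widehat\varphi(\xi)$, or $\widehat\varphi(\xi-(0,\dots,0,1))$ if $j=0$.
This gives the first two assertions. For the last one, take for $\varphi$ the characteristic function of $\Z_\ell^r$.
\end{proof}

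\subsection{Paramodular vectors}\label{sec.para}
Let $\pi$ be a tempered generic representation of $G(\Q_N)$,
and let $0\neq W\in\WW(\pi,\psi)$ transform under $J$ by $\chi$.
Then $\pi$ has Iwahori fixed vectors.
Let $g_\pi\in\Sp_{2n}(\C)$ be the Satake parameter of its cuspidal support.
Put $c_\lambda=\delta^{-1/2}(N^\lambda)W(N^\lambda)$, where $\delta$ is the modulus character of the Borel subgroup
and $N^\lambda$ is the torus element with $t_i=N^{\lambda_i}$.
The $c_\lambda$ grow at most polynomially.
For related formulas at general level, see \cite{Ch}.

\begin{prop}\label{para}
For $r\le n$ and $y=(y_1,\dots,y_r)$ in the unit polydisc,
\[
\sum_\lambda c_\lambda s_\lambda(y)=W(1)\prod_{i<j}(1-y_iy_j)\prod_i\frac{1+\epsilon_NN^{1/2}y_i}{\det(1-y_ig_\pi)}.
\]
\end{prop}
\begin{proof}
Denote the left hand side by $Z_r(y)$, and put
\[
\Xi_r(y)=Z_r(y)\prod_i\det(1-y_ig_\pi)\prod_{i<j}(1-y_iy_j)^{-1}.
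\]
This is holomorphic in the unit polydisc.
Let $\tau$ be tempered and unramified with Satake parameters $\beta_i$, and let $\re(s)=0$.
Put $y_i=\beta_iN^{-s-1/2}$ and $x_i=1/(Ny_i)$.
The group $K_H=J\cap H$ is hyperspecial in $H$. Let $f$ be its fixed vector with $f(1)=1$.
By Lemma \ref{exchange} and Shintani's formula, $\Psi(W,f)=Z_r(y)$ for a suitable measure on $H$.

The element $w'=w\bm(N)$ lies in $J$, normalizes $K_H$, and has $\chi(w')=\epsilon_N^r$.
The substitution $h\mapsto h\bm(N)^{-1}$ therefore replaces $W(\bar xhw)f^*(h)$ by $\epsilon_N^rW(\bar xh)f^\sharp(h)$,
where $f^\sharp(h)=\int_{Z_H}f(w^{-1}zhw')\,dz$ is $K_H$-invariant.
Since $Z_H\cap K_H$ has volume $N^{r(r-1)/2}$, the Gindikin--Karpelevich formula gives
\[
f^\sharp(1)=\omega_\tau(N)N^{-rs}\frac{L(2s,\tau,\wedge^2)}{L(1+2s,\tau,\wedge^2)}.
\]
Hence $\Psi^*(W,f)=\epsilon_N^rf^\sharp(1)Z_r(x)$.
By multiplicativity of the gamma factor,
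\[
\Gamma(s,\pi,\tau)=L(2s,\tau,\wedge^2)\prod_{i<j}(1-x_ix_j)\prod_i\frac{\det(1-y_ig_\pi)}{\det(1-x_ig_\pi)}.
\]
So Theorem \ref{FE} becomes
\[
\Xi_r(y)=\Xi_r(x)\prod_i\epsilon_NN^{1/2}y_i\qquad\text{on the torus }|y_i|=N^{-1/2}.
\]
Comparing Fourier coefficients, we see that $\Xi_r$ has degree at most $1$ in each variable.
It is thus a combination $\sum_{j\le r}b_j\,s_{(1^j)}(y)$ of elementary symmetric polynomials, with $b_0=W(1)$.
Setting $y_r=0$ gives $\Xi_{r-1}$, so the $b_j$ do not depend on $r$.
The relation for $\Xi_r$ gives $b_r=(\epsilon_NN^{1/2})^rb_0$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cond}]
We can choose $W$ in the Whittaker model of $\pi_N$ with $W(1)\neq0$.
The series $Z_1$ has no pole in the unit disc.
So $g_\pi$ has at most one eigenvalue of absolute value greater than $1$, and it must be $-\epsilon_NN^{1/2}$.
The tempered parameter of $\pi_N$ is therefore unramified,
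or the sum of an unramified parameter and the Steinberg parameter of $\GL_2$ twisted by the unramified character $N\mapsto-\epsilon_N$.
The latter has conductor $N$ and root number $\epsilon_N$.
\end{proof}

\subsection{Spectral measures}
For $\ell\ne N$ let $z_\ell$ be a polynomial class function on $\Sp_{2n}(\C)$, equal to $1$ for almost all $\ell$.
Let $W_\ell$ be the image of $W_\ell^\circ$ under the corresponding Hecke operator.

For each prime $\ell$, including $N$, the Whittaker--Plancherel formula \cite{De} gives
\begin{equation}\label{planch}
W_\ell=\int W_\pi\,d\nu_\ell(\pi),\qquad W_\pi\in\WW(\pi,\psi).
\end{equation}
Here $\pi$ runs over a compact set of tempered representations, $\nu_\ell$ is finite,
and the $W_\pi$ have the same right equivariance as $W_\ell$ and satisfy the tempered bound uniformly.
Put $d\mu_\ell=W_\pi(1)\,d\nu_\ell$, and let $\mu_\infty$ be the point mass at $\pi_\infty$.
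For $\ell\neq N$ the Casselman--Shalika formula gives $d\mu_\ell=z_\ell(g)\,dg$.

Now integrate Proposition \ref{para}, with $r=n$ and $y$ small, against $\nu_N$.
The left hand side becomes $1$, because $W_N(N^\lambda)=0$ for $\lambda\ne0$.
By \eqref{cauchy} we obtain
\begin{equation}\label{muN}
\int\spc_\lambda(g_\pi)\,d\mu_N(\pi)=s_\lambda(x_0),\qquad x_0=-\epsilon_NN^{1/2}.
\end{equation}
In other words, on polynomials $\mu_N$ is $\det(1-x_0g)^{-1}dg$, expanded as a power series in $x_0$.

\section{Local transforms}\label{sec.transform}
We now compute and estimate the spectral transforms of the functions
\[
F_v(h)=\int_{Y}W_v(w\bm(h)u)\psi^{-1}(u)\,du\qquad(h\in\GL_r(\Q_v)),
\]
which satisfy $F_v(uh)=\psi(u)F_v(h)$ for $u\in U_r$.
Throughout, $\tau$ is unitary and generic with exponents at most $\theta=\frac12-\frac1{n^2+1}$ in absolute value.
This holds for the local components of the generic automorphic spectrum \cite{MuS}.

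\subsection{Convergence}
Let $|u|\ge1$ be the largest absolute value of an entry of $u$.

\begin{lem}\label{size}
There is $C=C(n)$ such that $g=w\bm(h)u$ satisfies
\[
|\det h|\ll\|g\|^r,\qquad \|h\|\,|u|\ll\big(\|g\|\max(1,|\det h|^{-1})\big)^C.
\]
\end{lem}
\begin{proof}
For $j\le r$, the norm of $g^{-1}(e_1\wedge\dots\wedge e_j)$ lies between constant multiples of $\|g\|^{-r}$ and $\|g\|^r$.
Up to sign, this vector is obtained by applying $u^{-1}$ to the wedge of the last $j$ rows of $h$,
viewed in the span of $e_{-1},\dots,e_{-r}$.
For $j=r$ it is $\pm\det h\cdot u^{-1}(e_{-1}\wedge\dots\wedge e_{-r})$.
The coordinates of the last wedge include $1$ and a system of coordinates of $u^{-1}$.
This bounds $|\det h|$ and $|u|$.
The other values of $j$ then bound $\|h\|$.
\end{proof}

At $\ell$, let $F_{\ell,k}$ be the restriction of $F_\ell$ to $|\det h|=\ell^{-k}$.
By the lemma it is smooth and compactly supported modulo $U_r$, and it vanishes for $k\ll0$.
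If $W_\ell=W^\circ_\ell$ and $\ell$ is odd, the proof shows that $F_{\ell,k}=0$ for $k<0$,
and that only $u\in Y(\Z_\ell)$ contributes to $F_{\ell,0}$.
In that case $F_{\ell,0}$ is the function supported on $U_r\GL_r(\Z_\ell)$ with $F_{\ell,0}(uk)=\psi(u)$.

At $\infty$, a right derivative in $h$ costs a bounded power of $|u|$.
Fix $M$ large in terms of $n$, then $a_0$ large in terms of $M$, and then $A$ large in terms of $a_0$.
By \eqref{decay} and the lemma, $F_\infty|\det|^{a_0+\rho}$ and its derivatives of order at most $M$ are $O(\|h\|^{-M})$.

\subsection{The transform}
The invariant inner product on $\tau$ is given by integration over $U_r\bs P_r$.
For a function $F$ as above, there is thus a Whittaker function $F_\tau$ of $\tau^\vee$ such that
\[
\int_{U_r\bs\GL_r}FW'\,dh=\int_{U_r\bs P_r}F_\tau W'\,dp\qquad(W'\in\WW(\tau,\psi^{-1})).
\]
At $\infty$ it has finite but large smoothness, and is continuous. Put $J_\tau(F)=F_\tau(1)$.

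\begin{prop}\label{transform}
We have
\[
J_\tau(F_v|\det|^{s+\rho})=\int\Gamma(s,\pi,\tau)\,d\mu_v(\pi).
\]
At $\infty$ this holds for $\re(s)=a_0$.
At $\ell$ the right hand side, defined for $|\re(s)|<\frac12-\theta$, is rational in $\ell^{-s}$,
and the identity means that its expansion at $s=+\infty$ is $\sum_kJ_\tau(F_{\ell,k})\ell^{-k(s+\rho)}$.
\end{prop}
\begin{proof}
Put $I_{n-r}^*=I^*$ and $I^*_{j-1}(W)=\int I^*_j(W(\cdot\,u_j(y)))\psi^{-1}(u_j(y))\,dy$. Then
\[
I^*_{-1}(W_v)=\int_{U_r\bs\GL_r}F_vW'|\det|^{s+\rho}\,dh.
\]

Let $v=\infty$.
By \eqref{decay} and Lemma \ref{size}, the $I_j^*$ converge absolutely and are continuous on $\WW(\pi_\infty,\psi)$.
So are the $I_j$, since $\|h\|$ and the entries of $\bar x$ are bounded by a power of $\|\bm(h)\bar x\|$.
For the same reason, the half-plane of convergence of $\Psi^*$ contains $\re(s)=a_0$.
Letting $\varphi$ tend to the delta measure in \eqref{cell}, we get $I^*_{n-r}=\Gamma I_{n-r}$ from Theorem \ref{FE}.
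Lemma \ref{exchange} and dominated convergence give $I_j^*=\Gamma I_j$ by descending induction, down to $j=-1$.
The restrictions of the $W'$ to $P_r$ include all test functions on $(U_r\bs P_r,\psi^{-1})$ \cite{J}.
Letting them concentrate at the identity gives the assertion, as $W_\infty(1)=1$.

Let $v=\ell$, and fix $k$.
Choose $W'$ whose restriction to $P_r$ is concentrated so near the identity that pairing with it
evaluates $(F_{\ell,k})_\tau$ and all $W_\pi\circ\bm$ in \eqref{planch} at $1$.
Choose successively large lattices with characteristic functions $\varphi_0,\dots,\varphi_{n-r}$,
and put $T=T_{n-r}(\varphi_{n-r})\cdots T_0(\varphi_0)$.
Take $f$ as in \eqref{cell}, with $\varphi$ of integral $1$ and supported so near $1$ that it fixes $TW_\ell$ and all $TW_\pi$.

Since $TW_\ell$ has compact support modulo $U$, the integral $\Psi^*(TW_\ell,f)$ is a finite combination of values of $f^*$.
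It is therefore rational in $\ell^{-s}$.
For $\re(s)\gg0$ it equals $I^*(TW_\ell)$, which converges absolutely by Lemma \ref{size}.
For large lattices, the part of $I^*(TW_\ell)$ with $|\det h|=\ell^{-k}$ is $J_\tau(F_{\ell,k})\ell^{-k(s+\rho)}$.

On the other hand, for $|\re(s)|<\frac12-\theta$ and away from the poles of $f^*$,
the integrals $\Psi(TW_\pi,f)$ and $\Psi^*(TW_\pi,f)$ converge absolutely, uniformly in $\pi$.
Indeed, $\bar x$ is confined to a compact set, and the tempered bound reduces the torus integrals to convergent geometric series.
By Lemma \ref{exchange} we have $\Psi(TW_\pi,f)=I_{-1}(W_\pi)=W_\pi(1)$.
Hence \eqref{planch} and Theorem \ref{FE} give
\[
\Psi^*(TW_\ell,f)=\int\Gamma(s,\pi,\tau)W_\pi(1)\,d\nu_\ell(\pi).
\]
The right hand side does not depend on the choices, and the assertion follows.
\end{proof}

\subsection{Explicit formulas and bounds}
Put
\[
E_\infty(\tau,s)=\Gamma(s,\pi_\infty,\tau),\qquad
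E_\ell(\tau,s)=L(1,\tau\times\tau^\vee)\int\Gamma(s,\pi,\tau)\,d\mu_\ell(\pi).
\]
At $\ell$, write $L(s,\tau)=\prod_{i=1}^{r'}(1-\beta_i\ell^{-s})^{-1}$, and let $\beta_i^\vee$ be the corresponding numbers for $\tau^\vee$.
Set $x_i=\beta_i^\vee\ell^{s-1/2}$ and $y_i=\beta_i\ell^{-s-1/2}$.
By multiplicativity,
\[
\gamma(\hf+s,\pi\times\tau,\psi)=\varepsilon(\hf+s,\tau,\psi)^{2n}\prod_{i=1}^{r'}\frac{\det(1-y_ig_\pi)}{\det(1-x_ig_\pi)}.
\]
For tempered $\pi$ this is holomorphic in $\re(s)<\frac12-\theta$.
We may thus compute its integral for $\re(s)\ll0$, where \eqref{cauchy} applies.
When $\ell=N$, we adjoin to the $x_i$ the variable $x_0$ of \eqref{muN} and put $z_N=1$.
We obtain $E_\ell=e_\ell R_\ell(z_\ell)$, where
\begin{align*}
e_\ell&=\varepsilon(\hf+s,\tau,\psi)^{2n}\gamma(2s,\tau,\wedge^2,\psi)^{-1}\prod_{i<j}(1-x_ix_j)^{-1},\\
R_\ell(z)&=L(1,\tau\times\tau^\vee)\sum_\lambda s_\lambda(x)\int z(g)\,\spc_\lambda(g)\prod_j\det(1-y_jg)\,dg.
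\end{align*}
The last sum is finite. From now on $a=\re(s)>\frac12$, and
\[
\kappa=\kappa_r(a)=2na-(r-1)(2a-\hf)=2a(n-r+1)+\tfrac{r-1}2.
\]

\begin{lem}\label{bounds}
Let $\ell^c$ be the conductor of $\tau$ at $\ell$, and $C(\tau)$ its analytic conductor at $\infty$.
\begin{enumerate}
\item
We have $R_\ell(1)\ll1$, and $R_\ell(1)=1+O(\ell^{-2a})$ if $c=0$ and $\ell\neq N$.
For $\ell\ne N$ and $k\ge1$,
\[
R_\ell(\tr\,g^k)=R_\ell(1)\sum_ix_i^k+O(\ell^{(k-2)a+\eta k}).
\]
Also $R_\ell((\tr\,g)^k)\ll\ell^{ka}$ for $k\le4$.
\item
The function $e_\ell$ is holomorphic for $a>\frac12$.
For $\ell\ne N$ it is $O(\ell^{-\kappa c})$, and equals $L(2s,\tau,\wedge^2)$ if $c=0$.
Moreover $e_N\ll N^{-ra-(\kappa-\max(a,1))c}$.
\item
For $\frac12<a<A/4$, the function $E_\infty$ is holomorphic and is $O(C(\tau|\det|^{s-a})^{-\kappa+\eta})$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $|x_i|\le\ell^a$, $|y_j|\le\ell^{-a}$ and $L(1,\tau\times\tau^\vee)\asymp1$.
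Filter the class functions by giving $\spc_\lambda$ degree $|\lambda|$.
The associated graded ring is the ring of symmetric polynomials in $n$ variables $t_i$, with $\spc_\lambda\mapsto s_\lambda$.
If $y$ is given degree $-1$, the leading parts of $\det(1-yg)$ and $\tr\,g^k$ are $\prod(1-yt_i)$ and $\sum t_i^k$.

So if $z$ has degree $k$ and parity $(-1)^k$, the sum over $\lambda$ contains only monomials $x^\alpha y^\beta$
with $|\beta|\le2nr$ and $|\beta|+k-|\alpha|\in2\Z_{\ge0}$.
For $\ell\neq N$, the part with $|\alpha|=|\beta|+k$ is $\prod_{i,j}(1-x_iy_j)$ if $z=1$,
and is $\sum x_i^k$ times this product if $z=\tr\,g^k$.
Cauchy's estimate, applied to \eqref{cauchy}, bounds the coefficients by $O(2^{\eta k})$.
Finally $L(1,\tau\times\tau^\vee)=\prod(1-x_iy_j)^{-1}$ if $c=0$. These facts give (1).

(2) Let $V$ be the parameter of $\tau^\vee$, and let $V_0$ denote the inertia invariants killed by the monodromy.
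Let $\mathcal B$ be the multiset of Frobenius eigenvalues on $(\wedge^2V)_0/\wedge^2(V_0)$. Then
\[
\gamma(2s,\tau,\wedge^2)^{-1}\prod_{1\le i<j}(1-x_ix_j)^{-1}
=\frac{L(2s,\tau,\wedge^2)}{\varepsilon(2s,\tau,\wedge^2)}\prod_{\beta\in\mathcal B}(1-\beta\ell^{2s-1}),
\]
and $L(2s,\tau,\wedge^2)\ll1$.
The nonzero exponents of a unitary $\tau$ occur in opposite pairs.
So each $\beta$ either has $|\beta|\le1$, or belongs to a pair bounded by $\ell^{\vartheta}$ and $\ell^{-\vartheta}$ with $0<\vartheta<1$.
A pair contributes $O(\ell^{\max(4a-2,\,2a-1+\vartheta)})=O(\ell^{4a-1})$.
The product over $\mathcal B$ is thus $O(\ell^{(2a-1/2)|\mathcal B|})$.

If $c'$ is the conductor exponent of $\wedge^2V$, then
\[
c'+|\mathcal B|=\mathrm{Swan}(\wedge^2V)+\binom r2-\binom{r'}2\le(r-1)\big(\mathrm{Swan}(V)+r-r'\big)=(r-1)c.
\]
Here we applied $\binom r2-\binom m2\le(r-1)(r-m)$ with $m=r'$, and with $m$ the dimension of the invariants of each ramification group.
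Since $|\varepsilon(\frac12+s,\tau)|=\ell^{-ac}$, the case $\ell\ne N$ follows.

At $N$ there is the further factor $\prod_{i\ge1}(1-x_0x_i)^{-1}$.
Each $i$ corresponds to an unramified twist of a Steinberg parameter, of dimension $d_i$ and exponent $\theta_i$, say.
If $d_i=1$, then $|x_0x_i|=N^{a+\theta_i}$, and these $\theta_i$ add up to $0$. So we gain $N^{-a}$ for each such $i$.

If $d_i\ge2$, the exterior square of that block puts $N(\beta_i^\vee)^2$ in $\mathcal B$,
and the corresponding factor is $1-(x_0x_i)^2$.
It cancels the denominator and leaves $1+x_0x_i\ll\max(1,N^{a-1/2+\theta_i})$.
Pairing opposite exponents, this is at most $N^{a-1/2+\max(0,1-a)/2}$ for each $i$, in place of $N^{2a-1/2}$.
There are at most $c$ such blocks, and $r'\ge r-c$. The bound for $e_N$ follows.

(3) A pole with $\frac12<a<A/4$ can only come from $L(\frac12-s,\pi_\infty\times\tau^\vee)$,
and there only from a summand of $\tau$ induced from $(z/\bar z)^l$ and twisted by $|\cdot|^\nu$, with $|l-k_i|<A/2$.
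This holds for at most one $i$. The poles are simple and lie at $s+\nu\in\frac12+|l-k_i|+\Z_{\ge0}$.
The determinant of the same summand contributes $\Gamma_\R(1-2s-2\nu+d)^{-1}$ to $L(1-2s,\tau^\vee,\wedge^2)^{-1}$,
where $d\in\{0,1\}$ and $d\equiv2l+1\bmod2$. This vanishes at those points, so $E_\infty$ is holomorphic.

We have $C(\pi_\infty\times\tau)\asymp C(\tau)^{2n}$ and $C(\wedge^2\tau)\ll C(\tau)^{r-1}$.
Stirling's formula gives the bound away from the poles of the individual gamma functions.
The maximum principle on small discs gives it everywhere.
\end{proof}

\section{Reciprocity}\label{sec.recip}
We next assemble the local transforms into a global identity.

\subsection{The spectrum of $\GL_r$}
Let $\AAA_r$ be the set of isobaric sums $\tau=\tau_1\boxplus\dots\boxplus\tau_k$ of unitary cuspidal representations, of total degree $r$.
Put
\[
\bw(\tau)^{-1}=\lim_{s\to1}(s-1)^kL(s,\tau\times\tau^\vee).
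\]
The spectral measure $d\tau$ is, for each partition of $r$, a constant times the product of the measures on the cuspidal spectra.
The latter are counting measure across the lines $\{\tau_i|\det|^{it}\}$ and $dt$ along them.

The spectral decomposition, with the formula for the norm of a generic automorphic form in its Whittaker model (see \cite[Section 4]{JNu}),
gives for $F=\otimes F_v$
\begin{equation}\label{kuz}
\int_{[U_r]}\sum_{\gamma\in U_r(\Q)\bs\GL_r(\Q)}F(\gamma u)\psi^{-1}(u)\,du
=\int_{\AAA_r}\bw(\tau)J_{\tau_\infty}(F_\infty)\prod_\ell L(1,\tau_\ell\times\tau_\ell^\vee)J_{\tau_\ell}(F_\ell)\,d\tau.
\end{equation}
This holds first for smooth $F$ of compact support modulo $U_r(\A)$.
By continuity in a Sobolev norm, it extends to those $F_\infty$ whose derivatives of order at most $M$ are $O(\|h\|^{-M})$.
For $r=1$ it is Poisson summation: $\tau=\omega|\cdot|^{it}$ with $\omega$ a primitive Dirichlet character, $\bw(\tau)=1$ and $d\tau=dt/2\pi$.

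\begin{lem}\label{mass}
The $\tau\in\AAA_r$ of conductor $q$ with $C(\tau_\infty)\le T$ have total mass $O(q^{r+\eta}T^r)$ for $\bw(\tau)\,d\tau$.
\end{lem}
\begin{proof}
Let $K_1(T,\iota)\subset\GL_r(\R)$ be the set of matrices within $\iota$ of the identity whose last row is within $\iota/T$ of $(0,\dots,0,1)$.
By \cite[Theorem 7]{JNe}, for a small fixed $\iota$ there is a unit vector $W'$ in the Whittaker model of $\tau_\infty$
with $\re\,W'\gg1$ on $K_1(T,\iota)$.
At $\ell\mid q$, the new vector with $W'(1)=1$ has norm $\asymp1$ by the explicit formula of \cite{Ma}.

Let $f$ be the characteristic function of $K_1(T,\iota)\times K_1(q)$, normalized to have integral $1$, so that $f\ll(qT)^r$.
Let $K_f(x,y)=\sum_\gamma f(x^{-1}\gamma y)$.
By Bessel's inequality, the mass in question is $O(q^\eta)$ times the squared $L^2$-norm of $\int_{[U_r]}K_f(u,\cdot)\psi(u)\,du$.
We may take $u$ in a fixed compact subset of $U_r(\R)\times U_r(\widehat\Z)$.
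Then $\|K_f(u,\cdot)\|^2\ll\sup f$, because only boundedly many $\gamma\in\GL_r(\Z)$ contribute.
\end{proof}

For $\tau\in\AAA_r$ put $\ee(\tau,s)=E_\infty\prod_\ell e_\ell$.
Away from $N$ and the ramified primes, this is the partial $L$-function $L^S(2s,\tau,\wedge^2)$.
For $a\ge1$ it converges absolutely and is bounded.

For $\frac12<a<1$ we assume $\mathrm{GRH}_n$ and use analytic continuation.
The function $L^S(2s,\tau,\wedge^2)$ is a product of Rankin--Selberg and exterior square $L$-functions of the $\tau_i$.
These are holomorphic for $a>\frac12$ and bounded by an arbitrarily small power of the analytic conductor.
For the Rankin--Selberg factors this is \cite{Li}.
The exterior square factors have no poles off the lines of real part $0$ and $1$, and have finite order \cite{MS,GS},
so they are polynomially bounded by convexity.
Littlewood's three circles argument in the zero-free region then gives the claim.

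Write the conductor of $\tau$ as $q_0N^c$ with $N\nmid q_0$. Lemma \ref{bounds} now gives
\begin{equation}\label{major}
\ee(\tau,a)\prod_\ell\max(1,|R_\ell(1)|)\ll N^{-ra}\,(q_0C(\tau_\infty))^{-\kappa+\eta}\,N^{-(\kappa-\max(a,1)-\eta)c}.
\end{equation}
By Lemma \ref{mass}, the integral of the right hand side against $\bw(\tau)\,d\tau$ is $O(N^{-ra})$ provided that
\begin{equation}\label{conv}
\kappa>r+1\qquad\text{and}\qquad\kappa-a>r.
\end{equation}
Both conditions hold for
\[
a>a_r:=\frac{n+1}{2(n-r+1)}=\frac12+\frac r{2(n-r+1)},
\]
since then $\kappa>n+1+\frac{r-1}2$ and $\kappa-a>\frac{n+r}2$.

\subsection{The identity}
\begin{thm}\label{recip}
Let the $z_\ell$ be as in \eqref{planch}. Then
\[
\sum_{\pi\in\FF^\epsilon(N)}\bw(\pi)\prod_{\ell\ne N}z_\ell(g_\ell(\pi))
=\prod_{\ell\ne N}\int z_\ell\,dg+\sum_{r=1}^n\int_{\AAA_r}\bw(\tau)\,\ee(\tau,a)\prod_\ell R_\ell(z_\ell)\,d\tau.
\]
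In the $r$-th term $s=a$ may be any number with $a_r<a\le n+1$.
This is unconditional for $a\ge1$, and assumes $\mathrm{GRH}_n$ for $a<1$.
\end{thm}
\begin{proof}
Put $W=\otimes W_v$ and $\mathcal P(g)=\sum_{\gamma\in U(\Q)\bs G(\Q)}W(\gamma g)$.
By \eqref{decay} the series converges absolutely and is square integrable.
It generates copies of $\pi_\infty$, so it is cuspidal \cite{W1}.
Expanding it in an orthonormal basis and unfolding, we see that $W_{\mathcal P}(1)$ is the left hand side.

We now compute $W_{\mathcal P}(1)$ by the Bruhat decomposition.
A double coset $U\gamma U$ contributes only if $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U\cap\gamma^{-1}U\gamma$.
Its Weyl element is then the product of the longest elements of $G$ and of a standard Levi subgroup
$\GL_{n_1}\times\dots\times\GL_{n_k}\times\SO_{2(n-r)+1}$.
So we can take $\gamma=w_r\bm(h)t'$ with $h\in\GL_r(\Q)$ and $t'$ in the torus of $\SO(V')$.
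The condition on $\psi$ forces $t'=1$, as $\SO(V')$ is adjoint.

The term $r=0$ is $W(1)=\prod\int z_\ell\,dg$.
For $r\ge1$, the set $U(\Q)w_r\bm(\GL_r(\Q))U(\Q)$ is the disjoint union of the cosets $U(\Q)w_r\bm(h)u$
with $h\in U_r(\Q)\bs\GL_r(\Q)$ and $u\in Y(\Q)$.
Write $U=Y\,\bm(U_r)\,U'$ with $U'\subset\SO(V')$.
The group $U'$ commutes with $w_r\bm(h)$, and $U$ normalizes $(Y,\psi)$.
Unfolding the integral over $Y$, we find that this set contributes the left hand side of \eqref{kuz} for $F=\otimes F_v$.
By the product formula we may replace $F$ by $F|\det|^{a_0+\rho}$.

Split each $F_\ell$ into the $F_{\ell,k}$, and apply \eqref{kuz} to each resulting product.
By Proposition \ref{transform}, the local factors are $E_\infty(\tau,a_0)$ and the terms of the Laurent series of the $E_\ell$ at $s=a_0$.
Cauchy's estimate gives, for the sum of the absolute values of these terms, the bound
\[
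\sup_{\re(s)=a_0-2}|E_\ell(\tau,s)|\sum_{k\ge k_0(\ell)}\ell^{-2k},
\]
where $k_0(\ell)$ is independent of $\tau$ and is $0$ for almost all $\ell$.
By \eqref{major} and \eqref{conv} we may therefore sum under the integral. This proves the formula with $a=a_0$.

Finally, the integrand at $(\tau|\det|^{it},a)$ is its value at $(\tau,a+it)$.
On each line $\{\tau|\det|^{it}\}$ it is holomorphic in $s$ and decays by Lemma \ref{bounds} (3), so we can shift the contour.
The integral over $\AAA_r$ converges absolutely for both values of $a$.
\end{proof}

\section{Low-lying zeros}\label{sec.zeros}
In this last section we prove Theorem \ref{precise} and deduce the statements of the introduction.

\subsection{Removal of the oldforms}
Take $a=n+1$ in Theorem \ref{recip}. With all $z_\ell=1$ we get $\sum\bw(\pi)=1+O(N^{-1})$.

The members of conductor $1$ have only finitely many possible systems of Hecke eigenvalues, independently of $N$.
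Fix one of them, with traces $\lambda_p\in[-2n,2n]$, and put
\[
z_p=\lambda_p\,\tr\,g+(\lambda_p^2-1)((\tr\,g)^2-1).
\]
This has mean $0$, is bounded on the compact group, and takes a value at least $\frac34$ on the fixed system.
Apply Theorem \ref{recip} to $(\sum_{p\le T}z_p)^2$, with $T<N$.
If $m$ is the number of primes up to $T$, positivity shows that the fixed system has total weight $O(m^{-1}+N^{-1}T^{O(1)})$.
Taking for $T$ a small power of $N$, we conclude that the members of conductor $1$ have total weight $O(N^{-\delta})$.

\subsection{The sum over primes}
We apply the explicit formula to each $L(s,\pi)$.
The prime $N$ contributes $O(N^{-1/2})$ by temperedness.
By Lemma \ref{cond} and the previous subsection,
$\sum\bw(\pi)D(\pi,\phi)$ equals the first two terms in Theorem \ref{precise}, minus $2S/\log N$, up to $O(N^{-\delta})$. Here
\[
S=\sum_{p\ne N}\sum_{k\ge1}\frac{\log p}{p^{k/2}}\,\widehat\phi\Big(\frac{k\log p}{\log N}\Big)\sum_\pi\bw(\pi)\,\tr\,g_p(\pi)^k.
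\]
Theorem \ref{recip} gives $S=S_0+\dots+S_n$.
The integral $\int\tr\,g^k\,dg$ is $-1$ for even $k\le2n$ and $0$ otherwise.
So $S_0$ gives the third term in Theorem \ref{precise}.

Let $r\ge1$, and take $a$ slightly larger than $a_r$. Since $\sigma<n+1$, we then have
\begin{equation}\label{win}
\sigma(a-\hf)-ra<0.
\end{equation}
We insert the formula for $R_p(\tr\,g^k)$ from Lemma \ref{bounds} (1). Its error term is summed by
\[\sum_{p^k\le N^\sigma}(\log p)\,p^{-k/2+(k-2)a+\eta k}\ll N^{\sigma(a-1/2)+O(\eta)}.
\]
Its main term gives $R_p(1)$ times the terms of the sum
\[
\Sigma(\tau)=\sum_m\Lambda_{\tau^\vee}(m)\,m^{a-1}\,\widehat\phi\Big(\frac{\log m}{\log N}\Big),
\qquad\text{where }-\frac{L'}L(u,\tau^\vee)=\sum_m\frac{\Lambda_{\tau^\vee}(m)}{m^u}.
\]
The missing powers of $N$ can be restored within the same error, because $\theta<\frac12$. Put
\[
\Phi(u)=\int_0^\infty x^{u-1}\widehat\phi\Big(\frac{\log x}{\log N}\Big)dx=\phi\Big(\frac{u\log N}{2\pi i}\Big)\log N.
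\]
This is entire, and $\Phi(u)\ll_j N^{\sigma|\re(u)|}(1+|u|)^{-j}\log N$ for every $j$.
We write $\Sigma(\tau)$ as an integral of $-\frac{L'}{L}(u,\tau^\vee)\Phi(u+a-1)$ and move to $\re(u)=\frac12+\eta$.
By $\mathrm{GRH}_n$,
\[
\Sigma(\tau)=\sum_{j:\ \tau_j=|\cdot|^{it_j}}\Phi(a+it_j)+O\big(N^{\sigma(a-1/2)+O(\eta)}(q_0N^cC(\tau_\infty))^\eta\big).
\]
By \eqref{major}, \eqref{conv} and \eqref{win}, all these error terms contribute $O(N^{-\delta})$ to $S_r$.
Let $S_r^{\mathrm{pol}}$ be the contribution of the remaining sum over $j$.

\subsection{The polar terms for $r\ge2$}
\begin{prop}\label{polar}
For $r\ge2$ we have $S_r^{\mathrm{pol}}\ll N^{-\delta}$.
\end{prop}
\begin{proof}
Up to constants that depend only on the partition, $S_r^{\mathrm{pol}}$ is an integral over $\tau'\in\AAA_{r-1}$ and over $s_1$ with $\re(s_1)=a$.
Its integrand is $\Phi(s_1)\bw(\tau)\ee(\tau,s)\prod_\ell R_\ell(1)$, where $\tau=|\cdot|^{s_1-s}\boxplus\tau'$.
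We continue this analytically to the tube
\[
a=\re(s)>\hf,\qquad a-\hf<b=\re(s_1)\le a.
\]
First,
\[
\bw(\tau)=\frac{\bw(\tau')}{L(1+s_1-s,\tau'^\vee)L(1-s_1+s,\tau')}.
\]
By $\mathrm{GRH}_n$, the two $L$-functions do not vanish in the tube,
and their reciprocals are bounded by an arbitrarily small power of the analytic conductor.

Next, $\wedge^2\tau$ is the sum of $\wedge^2\tau'$ and a twist of $\tau'$.
The new variable $x_1=\ell^{s_1-1/2}$ satisfies $\prod_{j>1}(1-x_1x_j)=L(1-s_1-s,\tau_\ell'^\vee)^{-1}$.
So the new factor in $e_\ell$ is $L(s_1+s,\tau'_\ell)/\varepsilon(s_1+s,\tau_\ell')$, together with $(1-x_0x_1)^{-1}$ at $N$.
The global functional equation of $\tau'$ gives
\begin{equation}\label{split}
\ee(\tau,s)=\ee(\tau',s)\,\frac{\gamma(\frac12+s_1,\pi_\infty,\psi)\,L(1-s_1-s,\tau'^\vee)}{1+\epsilon_NN^{s_1}}.
\end{equation}
This is holomorphic in the tube, since $b>0$ and $a+b>\frac12$.
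By $\mathrm{GRH}_n$, the $L$-function in \eqref{split} is at most $(1+|s_1|)^{O(1)}$
times the analytic conductor of $\tau'|\det|^{s-a}$ to the power $2a-\frac12+\eta$.
Note that $\kappa_{r-1}(a)-(2a-\frac12)=\kappa_r(a)$.

Finally, the bounds for $R_\ell(1)$ used only $|x_i|\le\ell^a$, $|y_j|\le\ell^{-a}$ and $L(1,\tau_\ell\times\tau^\vee_\ell)\ll1$.
All three remain valid in the tube.

The integrand is therefore $\bw(\tau')|\Phi(s_1)|(1+|s_1|)^{O(1)}N^{-b}$ times at most
the right hand side of \eqref{major} for $\tau'$, with $\kappa=\kappa_r(a)$.
It is integrable over $\AAA_{r-1}$ if $\kappa>r$ and $\kappa-a>r-1$. These conditions hold for
\[
a>a_r':=\frac n{2(n-r+1)}=\frac12+\frac{r-1}{2(n-r+1)}.
\]
On each line $\{\tau'|\det|^{it}\}$ we shift $(s_1,s)$ inside the tube,
taking $a$ slightly larger than $a'_r$ and $b$ slightly larger than $a-\frac12$.
We get $S_r^{\mathrm{pol}}\ll N^{(\sigma-1)b-(r-1)a+\eta}$.
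At $a=a_r'$ and $b=a'_r-\frac12$ we have
\[
(\sigma-1)b-(r-1)a=\frac{(r-1)(\sigma-n-1)}{2(n-r+1)}<0,
\]
which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{precise}}
It remains to evaluate
\[
S_1^{\mathrm{pol}}=\frac1{2\pi i}\int_{(a)}\Phi(s)\prod_vE_v(\mathbf 1,s)\,ds.
\]
We have $E_\infty=\varepsilon(\frac12,\pi_\infty)X(s)$.
Put $x=\ell^{s-1/2}$ and $y=\ell^{-s-1/2}$, so that $xy=\ell^{-1}$.
For $j\le n$ the $j$-th exterior power of the standard representation has character $\sum_i\spc_{(1^{j-2i})}$,
and it is isomorphic to the $(2n-j)$-th. Hence, for $\ell\neq N$,
\[
E_\ell=\frac1{1-\ell^{-1}}\Big(\sum_{j=0}^ny^{2j}-xy\sum_{j=0}^{n-1}y^{2j}\Big),
\]
which is the Euler factor of $Z(s)$. In the same way, for $\re(s)>0$,
\[
E_N=\frac{1-x_0y+O(N^{-1})}{(1-N^{-1})(1-x_0x)}=\epsilon_NN^{-s}\big(1+O(N^{-1})\big).
\]
We shift the contour to a small $b>0$ and obtain
\[
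S_1^{\mathrm{pol}}=\frac\epsilon{2\pi i}\int_{(b)}N^{-s}X(s)Z(s)\Phi(s)\,ds+O(N^{-1/2}).
\]
The integral is independent of $b\in(0,1)$, and it gives the last term in Theorem \ref{precise}. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{nonvan}}
In Theorem \ref{precise}, the second term tends to $0$, and the third tends to $\frac12\phi(0)$ by the prime number theorem.
In the last term take $b=1/\log N$ and $s=u/\log N$. Since $X(0)=1$ and $sZ(s)\to\frac12$, it tends to
\[
-\frac\epsilon{2\pi i}\int_{(1)}\int_\R e^{u(t-1)}\widehat\phi(t)\,dt\,\frac{du}u=-\epsilon\int_1^\infty\widehat\phi(t)\,dt.
\]
The limit is thus $\widehat\phi(0)+\frac12\phi(0)-\epsilon\int_1^\infty\widehat\phi$, which is the expression in Theorem \ref{main}.

For the corollary we argue as in \cite{ILS}.
Choose $\phi\ge0$ with $\phi(0)=1$ approximating $(\sin(\pi\sigma x)/\pi\sigma x)^2$, and let $\sigma\to n+1$.
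Then $D(\pi,\phi)$ is at least the order of vanishing at $s=\frac12$.
The limit in Theorem \ref{main} approaches $2\sigma^{-1}-\frac12\sigma^{-2}$ for $\epsilon=1$, and $1+\frac12\sigma^{-2}$ for $\epsilon=-1$.
For the members of conductor $N$, the order of vanishing is even in the first case and odd in the second.
So the proportions with non-minimal order are asymptotically at most $\sigma^{-1}-\frac14\sigma^{-2}$ and $\frac14\sigma^{-2}$. \qed

\end{document}
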